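\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=black,citecolor=blue]{hyperref}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\supp}{supp}

\title[Unique continuation characterizes powers of Laplacians]
{Unique continuation for higher order parabolic equations characterizes powers of Laplacians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $P=\partial_t+A(t,x,D_x)$ be a parabolic operator of order $2m$ with smooth real coefficients in $n\geq3$ space variables. Suppose that at one point the principal symbol of $A$ is not a power of a quadratic form. We prove that, for a smooth real potential $V$, the equation $Pu=Vu$ has a solution which vanishes near that point and equals $1$ outside a small neighborhood of it. Conversely, unique continuation holds when $A$ is a power of a second order elliptic operator, up to terms of order $[3m/2]$. In particular, a fourth order operator has the unique continuation property if and only if its principal symbol is the square of a Riemannian metric. In the plane, on the contrary, all fourth order operators with constant coefficients have the property.
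\end{abstract}

\maketitle

\section{Introduction}

Let $X=I\times\Omega$, where $I$ is an open interval and $\Omega\subset\R^n$ is open and connected. Consider the operator
\begin{equation}\label{P}
P=\partial_t+A(t,x,D_x),\qquad A=\sum_{|\alpha|\leq2m}c_\alpha(t,x)\partial_x^\alpha,
\end{equation}
with real coefficients $c_\alpha\in C^\infty(X)$. We assume that $P$ is parabolic:
\[
a(t,x,\xi)=(-1)^m\sum_{|\alpha|=2m}c_\alpha(t,x)\xi^\alpha>0,\qquad \xi\in\R^n\setminus\{0\}.
\]
We say that $P$ has the \emph{unique continuation property} if, for every $V\in C^\infty(X)$, a smooth solution of $Pu=Vu$ which vanishes near a point $(t_0,x_0)$ must vanish near $\{t_0\}\times\Omega$. Every second order parabolic operator has this property. The purpose of this paper is to find out which principal symbols of higher order admit it. The answer is given by two theorems.

\begin{theorem}\label{thm1}
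Let $n\geq3$, and suppose that $a(t_0,x_0,\cdot)$ is not the $m$-th power of a quadratic form. Then for every open neighborhood $U\subset X$ of $(t_0,x_0)$ there are real functions $u,V\in C^\infty(X)$ such that
\[
Pu=Vu\ \text{ in }X,\qquad u\equiv0\ \text{ near }(t_0,x_0),\qquad u\equiv1\ \text{ in }X\setminus U.
\]
\end{theorem}

\begin{theorem}\label{thm2}
Let $m,n\geq1$, and let $L=L(t,x,D_x)$ be a second order operator with smooth coefficients and a real positive definite principal symbol. Suppose that $\partial_tu,\partial_x^\alpha u\in L^2_{\rm loc}(X)$ for $|\alpha|\leq2m$, and that locally in $X$
\begin{equation}\label{ineq}
|\partial_tu+L^mu|\leq C\sum_{|\alpha|\leq[3m/2]}|\partial_x^\alpha u|.
\end{equation}
If $u$ vanishes near $(t_0,x_0)$, then it vanishes near $\{t_0\}\times\Omega$.
\end{theorem}

If $a(t,x,\cdot)$ is a power of a quadratic form at every point, then $g=a^{1/m}$ is a smooth Riemannian metric on covectors, depending on time. Since $[3m/2]=2m-1$ when $m=2$, we obtain at once the following classification.

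\begin{corollary}\label{cor}
Let $n\geq3$.
\begin{enumerate}
\item A symbol $a$ is the principal symbol of some operator \eqref{P} with the unique continuation property if and only if $a=g^m$ for a Riemannian metric $g$.
\item Suppose that $A$ is any operator of order four as above, or that $A=a(D_x)$ has constant coefficients and is homogeneous of any order. Then $P$ has the unique continuation property if and only if $a=g^m$.
\end{enumerate}
\end{corollary}

For example, in three space dimensions the property holds for $\partial_t+\Delta^2$. It fails for $\partial_t+\partial_1^4+\partial_2^4+\partial_3^4$, and for $\partial_t+\Delta^2+\epsilon\partial_1^4$ with any $\epsilon>0$.

When the coefficients and the potential are analytic, Holmgren's theorem gives unique continuation whatever the symbol is. Quantitative results in that setting, with applications to control, are due to Escauriaza, Montaner and Zhang \cite{EMZ}. Without analyticity, the second order case goes back to Mizohata \cite{M}; see also Saut and Scheurer \cite{SS} and Isakov \cite{I}. Isakov also treated all orders when $n=1$. For $m,n>1$, the positive results that we know of concern powers of the Laplacian. Huang \cite{Hu} proved uniqueness for \eqref{ineq} with $L=-\Delta$ through an entire hyperplane, and this was our starting point. As he notes, a local statement for $\partial_t+(-\Delta)^m$ is already claimed in \cite{SS}. Guerrero and Kassab \cite{GK} proved a global Carleman estimate for $\partial_t+\Delta^2$. Theorem \ref{thm2} belongs to this line of work, and its proof uses classical means, namely the iteration of second order estimates as in Protter \cite{Pr}. Our main contribution is Theorem \ref{thm1}, which shows that for $n\geq3$ no other principal symbol is possible.

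Smooth counterexamples to unique continuation have a long history; see Pli\'s \cite{Pl} and H\"ormander \cite[Chapter VIII]{H}. The closest work is that of Alinhac \cite{A}, who showed that a strict violation of pseudo convexity leads, under nondegeneracy assumptions, to non-uniqueness with a complex potential. Lascar and Zuily \cite{LZ} and Khalgui-Ouna\"\i es \cite{KO} obtained such results for operators with a real anisotropic principal symbol, such as the Schr\"odinger operator. The parabolic symbol $i\eta+a(\xi)$ has no real zeros other than the origin. The obstruction here comes from complex multiple roots of
\[
z\mapsto i\eta+a(\xi+zN),\qquad \eta\in\R\setminus\{0\}.
\]
The key fact is algebraic: when $n\geq3$, such roots exist for an open set of normals $N$, unless $a$ is a power of a quadratic form. No genericity is needed. The reason is that the critical values of $z\mapsto a(\xi+zN)$ at non-real critical points turn monotonically around the origin when the frame $(\xi,N)$ rotates.

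Each multiple root gives localized approximate solutions, of the kind used in \cite{H} to derive necessary conditions for Carleman estimates. We add these with random coefficients and then correct the sum along its nodal set. A random superposition of localized waves, used to keep a function and its gradient from vanishing together, also appears in the recent counterexamples to Yau's nodal bound \cite{O}. Here only the spatial gradient is useful, so common zeros cannot be avoided in this way and have to be treated separately.

The restriction $n\geq3$ is necessary. Proposition \ref{plane} shows that in the plane every fourth order operator with constant coefficients has the unique continuation property, although the multiple roots are still there. We do not classify the remaining planar operators. Nor do we determine, when $m\geq3$ and $a=g^m$, the effect of terms of order strictly between $[3m/2]$ and $2m$.

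Section \ref{sec2} contains the algebraic lemmas, and Section \ref{sec3} two Carleman estimates. The approximate solutions are built in Section \ref{sec4}, and the two theorems are proved in Section \ref{sec5}. Section \ref{sec6} gives the planar result and a consequence for controllability.

Throughout, $D=i^{-1}\partial$, $x=(x',x_n)$, and $\|\cdot\|$ is the $L^2$ norm. The dot product on $\CC^n$ is bilinear. The gradient and Hessian of a polynomial $a$ are $a'$ and $a''$. We fix $\chi\in C_c^\infty(-2,2)$ with $0\leq\chi\leq1$ and $\chi=1$ on $[-1,1]$.

\section{Preliminaries}\label{sec2}

In this section $a$ is a \emph{positive form}, that is, a real homogeneous polynomial of degree $2m$ which is positive on $\R^n\setminus\{0\}$. We call $a$ a \emph{power} if it is the $m$-th power of a quadratic form. A point $\zeta\in\CC^n$ is called \emph{glancing} if
\begin{equation}\label{gl}
a(\zeta)\in i\R\setminus\{0\},\qquad a'(\zeta)\cdot\im\zeta=0.
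\end{equation}
This condition is invariant under conjugation and under nonzero real factors. At a glancing point $\im\zeta\neq0$, and Euler's identity gives
\begin{equation}\label{euler}
a'(\zeta)\cdot\re\zeta=2m\,a(\zeta)\neq0.
\end{equation}
Hence $\re\zeta$ and $\im\zeta$ span a two dimensional plane $\Pi(\zeta)\subset\R^n$.

Let $\Pi$ be a plane with orthonormal basis $\xi,N$, and put
\[
\xi_\theta=\xi\cos\theta+N\sin\theta,\qquad N_\theta=-\xi\sin\theta+N\cos\theta,\qquad f_\theta(z)=a(\xi_\theta+zN_\theta).
\]
The leading coefficient of $f_\theta$ is positive. So its critical points can be arranged in $2m-1$ continuous \emph{branches} $z(\theta)$, which are analytic off a discrete set. Where the branch is analytic, the critical value $\kappa(\theta)=f_\theta(z(\theta))$ satisfies
\[
\frac{d\kappa}{d\theta}=a'\cdot(N_\theta-z\xi_\theta)=-2mz\kappa,
\]
because $a'\cdot N_\theta=0$ and $a'\cdot\xi_\theta=2m\kappa$. By continuity,
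\begin{equation}\label{flow}
\kappa(\theta)=\kappa(0)\exp\Big(-2m\int_0^\theta z(s)\,ds\Big),\qquad\theta\in\R.
\end{equation}
Up to real factors, the glancing points with $\Pi(\zeta)=\Pi$ are exactly the points $\xi_\theta+z(\theta)N_\theta$ with $0\leq\theta\leq\pi$ and $\kappa(\theta)\in i\R\setminus\{0\}$.

\begin{lemma}\label{lm21}
Up to real factors, there are finitely many glancing points with $\Pi(\zeta)=\Pi$. If $a|_\Pi$ is not a power, there is at least one.
\end{lemma}

\begin{proof}
By \eqref{flow}, on each branch either $\kappa\equiv0$, or $\kappa$ never vanishes and $(\arg\kappa)'=-2m\im z$. If $z(\theta)$ is real then $\kappa(\theta)>0$. Thus in the second case the zeros of $\re\kappa$ are isolated, which proves finiteness.

If $a|_\Pi$ is not a power, $f=f_0$ has two distinct zeros in the upper half plane $\CC_+$. The rational function
\[
R(z)=z-2mf(z)/f'(z),
\]
familiar from Laguerre's theory of polar derivatives, fixes both and is not the identity. By the Schwarz lemma it does not map $\CC_+$ into itself. Since $R(\CC_+)$ is connected and meets $\CC_+$, there is $w\in\CC_+$ with $R(w)\in\R\cup\{\infty\}$. In particular $f(w)\neq0$. At $\zeta=\xi+wN$ the numbers
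\[
a'\cdot\xi=2mf(w)-wf'(w),\qquad a'\cdot N=f'(w)
\]
are linearly dependent over $\R$, so $a'(\zeta)\cdot N_{\theta_0}=0$ for some $\theta_0$. The point $\zeta$ is not a multiple of a real vector, so it is a multiple of $\xi_{\theta_0}+zN_{\theta_0}$ with $z\notin\R$. We have found a branch with $\kappa\neq0$ and $z(\theta_0)\notin\R$.

Consider the maximal interval around $\theta_0$ on which $z(\theta)\notin\R$. There $\arg\kappa$ is strictly monotone. If the interval is bounded, then $\kappa>0$ at both ends, so $\arg\kappa$ changes by at least $2\pi$. If it is unbounded, the change is infinite. Indeed, $|\im z(\theta)|$ is then bounded below by a positive measurable periodic function, namely the least of $1$ and the numbers $|\im z|$, where $z$ runs over the non-real critical points of $f_\theta$. In both cases $\kappa$ meets $i\R\setminus\{0\}$.
\end{proof}

The next lemma is where $n\geq3$ is used.

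\begin{lemma}\label{lm22}
If $n\geq3$ and $a$ is not a power, there is a glancing point with $\re a'(\zeta)\neq0$.
\end{lemma}

\begin{proof}
A continuous function obeying the parallelogram law is a quadratic form. So $a^{1/m}$ violates this law on some plane. Restricting $a$ to a subspace containing that plane, we may assume $n=3$. The planes on which the law is violated form a nonempty open set.

Let $\Gamma$ be the semialgebraic set of glancing points with $a(\zeta)=i$. Every glancing point is a real multiple of a point of $\Gamma$ or of its conjugate. By Lemma \ref{lm21}, the map $\zeta\mapsto\Pi(\zeta)$ on $\Gamma$ has finite fibers, and its image has interior points. Thus $\dim\Gamma=2$, and
\[
\Gamma=\Sigma_1\cup\dots\cup\Sigma_k\cup\Gamma',\qquad k\geq1,
\]
where the $\Sigma_l$ are connected real analytic surfaces and $\Gamma'$ is semialgebraic of dimension at most one (see \cite[Sections 2.8 and 2.9]{BCR}). Assume, for a contradiction, that $v=a'(\zeta)$ belongs to $i\R^3$ everywhere on $\Gamma$.

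\emph{Step 1: $v$ is constant on each $\Sigma_l$.} Let $\mathcal T$ be the tangent plane of $\Sigma_l$ at $\zeta$, let $N=\im\zeta$, and let $\dot\zeta\in\mathcal T$. Differentiating the relations $a=i$, $\re v=0$ and $v\cdot N=0$ gives
\[
v\cdot\dot\zeta=0,\qquad a''\dot\zeta\in i\R^3,\qquad N\cdot a''\dot\zeta+v\cdot\im\dot\zeta=0.
\]
Since $v$ is imaginary, the first relation implies $v\cdot\im\dot\zeta=0$. Hence $N\cdot a''\dot\zeta=0$. Also $N\cdot a''\zeta=(2m-1)N\cdot v=0$.

Suppose that $\mathcal T$ is not a complex line. Since $v\cdot\zeta\neq0$, the plane $\mathcal T$ and the vector $\zeta$ then span $\CC^3$ over $\CC$, and so $a''(\zeta)N=0$. The same holds at nearby points of $\Sigma_l$. The real cone over these points is a totally real manifold of dimension three on which $\det a''=0$. Therefore $\det a''\equiv0$. This is impossible: if $c$ is the minimum of $a$ on the real unit sphere, then $a''\geq c(|\xi|^{2m})''>0$ at a point where it is attained.

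So $\mathcal T$ is a complex line. Then $a''\mathcal T$ is a complex subspace of $i\R^3$, hence zero, and $v$ is constant on $\Sigma_l$.

Write $v=2m\,i\,y_l$ on $\Sigma_l$, with $y_l\in\R^3$. By Euler's identity $y_l\cdot\zeta=1$ on $\Sigma_l$. This has two consequences.
\begin{enumerate}
\item[(a)] For a dense set of planes $\Pi$, namely those not in the image of $\Gamma'$, every glancing point with $\Pi(\zeta)=\Pi$ satisfies $y_l\cdot\im\zeta=0$ for some $l$.
\item[(b)] The form $b(\zeta)=a(\zeta)-i(y_1\cdot\zeta)^{2m}$ vanishes on $\Sigma_1$ together with its gradient. The projective curve $b=0$ thus has infinitely many singular points, so $b$ is divisible by $S^2$ for a nonconstant form $S$. Neither $b$ nor $S$ has a zero in $\R^3\setminus\{0\}$.
\end{enumerate}

\emph{Step 2: (a) and (b) are incompatible.} Let $\Pi_0=y_1^\perp$, and let $\zeta_*\neq0$ be a zero of $S$ in the complexification of $\Pi_0$. For an orthonormal basis $\xi,N$ of $\Pi_0$, the number
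\[
z_*(\theta)=\frac{\zeta_*\cdot N_\theta}{\zeta_*\cdot\xi_\theta}=\frac d{d\theta}\log(\zeta_*\cdot\xi_\theta)
\]
is a non-real zero of $f_\theta$. Since $\xi_{\theta+\pi}=-\xi_\theta$, the integral of $\im z_*$ over any interval of length $\pi$ is an odd multiple of $\pi$. So there is $\theta_*\in(0,\pi)$ with
\begin{equation}\label{half}
2m\int_0^{\theta_*}|\im z_*|\,d\theta=\pi.
\end{equation}
We can prescribe $N_{\theta_*}$ first and rotate backwards to find the basis. We do this so that $y_l\cdot N_{\theta_*}\neq0$ whenever $y_l$ is not parallel to $y_1$.

Choose planes $\Pi_j\neq\Pi_0$ as in (a), with orthonormal bases $(\xi^j,N^j)\to(\xi,N)$ such that $N^j\in\Pi_0$. This is possible because the planes other than $\Pi_0$ which have such a basis within distance $1/j$ of $(\xi,N)$ form a nonempty open set. The polynomial $S(\xi^j+zN^j)$ has a zero $z_j(0)$ tending to $z_*(0)$. By (b), and since $y_1\cdot N^j=0$, it is a critical point of $a(\xi^j+zN^j)$ with critical value
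\[
\kappa_j(0)=i(y_1\cdot\xi^j)^{2m}\neq0.
\]
Continue it to a branch $z_j(\theta)$ for the plane $\Pi_j$. These branches are uniformly bounded and $\kappa_j(0)\to0$. By \eqref{flow}, $\kappa_j\to0$ uniformly on $[0,\pi]$. Hence the distance from $z_j(\theta)$ to the zeros of $f_\theta$ tends to zero uniformly. Distinct zeros of $f_\theta$ correspond to distinct fixed complex lines, so they never meet. By continuity, $z_j\to z_*$ uniformly on $[0,\pi]$.

Now \eqref{flow} and \eqref{half} give $\theta_j\to\theta_*$ with $\kappa_j(\theta_j)\in i\R\setminus\{0\}$. The corresponding glancing point has imaginary part parallel to $N^j_{\theta_j}$. For large $j$ this vector is not orthogonal to $y_1$, since $\Pi_j\cap\Pi_0=\R N^j$ and $0<\theta_j<\pi$. It is not orthogonal to the $y_l$ which are not parallel to $y_1$, since it tends to $N_{\theta_*}$. This contradicts (a).
\end{proof}

\begin{lemma}\label{lm23}
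Let $n\geq3$, and suppose that $a$ is not a power. Then there are $N_0\in\R^n\setminus\{0\}$ and $C>0$ with the following property. If a positive form $\tilde a$ is close to $a$, and $q\in\R^n$ is close to $N_0$ or to $-N_0$, then $\tilde a$ has a glancing point with
\[
\im\zeta=-q,\qquad|\zeta|\leq C,\qquad|\tilde a(\zeta)|\geq1/C.
\]
\end{lemma}

\begin{proof}
Let $\zeta_0=\xi_0+iN_0$ be given by Lemma \ref{lm22}, and put $e=\re a'(\zeta_0)\neq0$. Take a small closed disc around $i$ containing no other critical point of $a(\xi_0+zN_0)$. For small real $s$ and $(\tilde a,N)$ near $(a,N_0)$, the polynomial $\tilde a(\xi_0+se+zN)$ has a constant positive number of critical points in the disc, counted with multiplicity. Let $\mu(s,\tilde a,N)$ be the largest real part of their critical values. This function is continuous.

When $(\tilde a,N)=(a,N_0)$, each of these critical values $\kappa(s)$ satisfies $\re\kappa(0)=0$ and, apart from finitely many $s$,
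\[
\frac d{ds}\re\kappa=e\cdot\re a'(\xi_0+se+z(s)N_0)>0.
\]
So $\mu<0$ at $s=-s_0$ and $\mu>0$ at $s=s_0$, for a small $s_0>0$. These inequalities persist for $(\tilde a,N)$ close to $(a,N_0)$, and then $\mu=0$ for some $|s|<s_0$. This gives a glancing point $\xi_0+se+zN$ of $\tilde a$ near $\zeta_0$. Take $N=\pm q$ and divide by $\mp\im z$.
\end{proof}

\section{Carleman estimates}\label{sec3}

The first estimate is for Theorem \ref{thm2}. Its weight is the one of \cite{Hu}, made slightly concave in $x'$.

\begin{lemma}\label{lm31}
There are $\gamma\in(0,\frac12)$, $C>0$ and an integer $k$ with the following property. Let $L$ be as in Theorem \ref{thm2}, with coefficients within $\gamma$ of those of $-\Delta$ in the $C^k$ norm on $X_0=\{|t|<1,\ |x|<\frac12\}$. Let
\[
\phi=x_n+\frac{x_n^2}2-\gamma|x'|^2-\beta t^2,\qquad\beta\geq0.
\]
Then for $\tau\geq\tau_0(\beta)$ and $u\in C_c^\infty(X_0)$,
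\begin{equation}\label{carl}
\sum_{|\alpha|\leq2m}\tau^{\frac{3m}2-|\alpha|}\|e^{\tau\phi}D_x^\alpha u\|\leq C\|e^{\tau\phi}(\partial_t+L^m)u\|.
\end{equation}
\end{lemma}

\begin{proof}
Write $\|v\|_s^2=\sum_{|\alpha|\leq s}\tau^{2(s-|\alpha|)}\|D_x^\alpha v\|^2$ and $L_\tau=e^{\tau\phi}Le^{-\tau\phi}$. We first fix $t$ and show that, if $\omega\in\CC$ and $\re\omega\leq|\omega|\cos\frac\pi{2m}$, then for large $\tau$
\begin{equation}\label{second}
\tau^{-1/2}\|v\|_{s+2}\leq C\|(L_\tau-\omega)v\|_s,\qquad0\leq s\leq2m-2,\quad v\in C_c^\infty(|x|<\tfrac12).
\end{equation}
An error $O(\|v\|_{s+1})$ on the right can be absorbed. So by commuting with derivatives it suffices to treat $s=0$, and we may assume $L=\sum D_jg^{jl}D_l$ with $(g^{jl})$ real and symmetric.

Since $(Lv,v)\geq0$, the condition on $\omega$ gives $\|Lv\|\leq C\|(L-\omega)v\|$. Also $\|(L_\tau-L)v\|\leq C\tau\|v\|_1$. By ellipticity and interpolation,
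\begin{equation}\label{ell}
\|v\|_2\leq C\|(L_\tau-\omega)v\|+C\tau^2\|v\|.
\end{equation}
Next, $L_\tau=S+iB$ with the symmetric operators
\[
S=L-\tau^2\sum g^{jl}\phi_j\phi_l,\qquad B=\tau\sum(\phi_jg^{jl}D_l+D_jg^{jl}\phi_l),\qquad\phi_j=\partial_j\phi.
\]
Hence $\|(L_\tau-\omega)v\|^2\geq(i[S,B]v,v)$. For $L=-\Delta$ and $\gamma=0$,
\[
i[S,B]=4\tau D_n^2+4\tau^3(1+x_n)^2\geq\tau^3.
\]
In general the quadratic form differs from this one by $O(\gamma\tau\|v\|_1^2)$. Together with \eqref{ell}, this gives
\[
\tau^{-1}\|v\|_2^2\leq C\|(L_\tau-\omega)v\|^2+C\gamma\tau^{-1}\|v\|_2^2,
\]
and \eqref{second} follows when $\gamma$ is small.

For real $\eta$, all roots of $\omega^m=-i\eta$ satisfy our condition. We apply \eqref{second} to the $m$ factors of $i\eta+L_\tau^m$ and use Plancherel's formula in $t$. If $L$ is independent of $t$, we get, now with space-time norms,
\begin{equation}\label{iter}
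\tau^{-m/2}\|v\|_{2m}\leq C\|(\partial_t+L_\tau^m)v\|.
\end{equation}
For general $L$, take a partition of unity $\sum\theta_j(t)^2=1$ at scale $\tau^{-m}$. Apply \eqref{iter} to $\theta_jv$, with $L$ frozen at a point of $\supp\theta_j$, and sum the squares. The errors caused by $\theta_j'$ and by the freezing are at most $C\tau^m\|v\|+C\tau^{-m}\|v\|_{2m}\leq C\tau^{-m}\|v\|_{2m}$, so \eqref{iter} remains true. Finally take $v=e^{\tau\phi}u$. Conjugating $\partial_t$ adds a term of norm at most $2\beta\tau^{1-2m}\|v\|_{2m}$, which is absorbed for $\tau\geq\tau_0(\beta)$.
\end{proof}

In the rest of this section $n=2$, and $a$ is a positive form of degree four which is not a square. We write $p(\zeta)=i\eta+a(\zeta)$ and $p^{(\alpha)}=\partial_\zeta^\alpha p$. All constants are independent of $\eta\in\R$. By Lemma \ref{lm21} glancing points exist, and the next inequality measures how much is lost near them.

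\begin{lemma}\label{lm32}
There is $C>0$ such that, if $\im\zeta=(b,\tau)$ with $\tau\geq C(1+|b|)$, then
\[
(1+|b|)^{1/2}|\zeta|^3\leq C\tilde p,\qquad\text{where }\ \tilde p=\sum_{k=0}^4\tau^{k/2}|p^{(0,k)}(\zeta)|.
\]
\end{lemma}

\begin{proof}
Otherwise there is a sequence of points $(\eta,\zeta)$ with $1+|b|=o(\tau)$ and $\tilde p=o((1+|b|)^{1/2}\Lambda^3)$, where $\Lambda=|\zeta|+|\eta|^{1/4}$. We may assume $(\eta/\Lambda^4,\zeta/\Lambda)\to(\eta^0,\zeta^0)\neq0$. Then $\zeta^0_1$ is real and $i\eta^0+a(\zeta^0)=0$. By parabolicity $\zeta_2^0$ is not real. So $\tau\approx\Lambda$, and therefore $\partial_2a(\zeta^0)=0$.

It follows that $\zeta^0_1\neq0$, and that $z_0=\zeta^0_2/\zeta^0_1$ is a non-real critical point of $a(1,z)$ with a critical value $\kappa\in i\R$. Since $a$ is not a square, $\kappa\neq0$. A non-real zero of a real cubic is simple, so the critical point is nondegenerate. With $d=|\zeta_2-z_0\zeta_1|$ we thus have along the sequence
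\[
|p^{(0,2)}|\approx\Lambda^2,\qquad|p^{(0,1)}|\approx\Lambda^2d,\qquad p=i\eta+\kappa\zeta_1^4+O(\Lambda^2d^2).
\]
Put $r=\tilde p/\Lambda^3$. The first two relations give $r\geq1/C$ and $d\leq Cr\Lambda^{1/2}$. Since $|\re(\kappa\zeta_1^4)|\approx|b|\Lambda^3$, the real part of the third gives $|b|\leq C(r+r^2)$. Hence $1+|b|\leq Cr^2$, a contradiction.
\end{proof}

This suggests a weight of Phragm\'en--Lindel\"of type, whose concavity in $x_1$ is controlled by its slope in $x_1$.

\begin{lemma}\label{lm33}
There are $c,Y,C>0$ such that, with $\Phi=e^{x_2}-\cosh(cx_1)$,
\[
\sum_{|\alpha|\leq3}\|e^{\Phi+(3-|\alpha|)x_2}D^\alpha u\|\leq C\|e^\Phi p(D)u\|
\]
for all $u\in C_c^\infty(\R^2)$ supported in $\{x_2\geq Y,\ c|x_1|\leq x_2+2\}$.
\end{lemma}

\begin{proof}
The constants below do not depend on the small number $c$ or on the large number $Y$. Put $\mu_1=(c\cosh cx_1)^{1/2}$, $\mu_2=e^{x_2/2}$ and
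\[
\mathcal N(u)^2=\sum_\alpha\|e^\Phi\mu^\alpha p^{(\alpha)}(D)u\|^2+\sum_{|\alpha|\leq3}\|e^\Phi\mu_2^{6-2|\alpha|}D^\alpha u\|^2.
\]
The function $(\sqrt c\mu_1)^{-1}$ has Lipschitz constant at most $\frac12$. So we can cover the region, with bounded overlap, by rectangles with sides comparable to $(\sqrt c\mu_1)^{-1}$ and $1$. On each of them $\mu_1$ and $\mu_2$ are constant up to bounded factors. There is a subordinate partition of unity $\sum\theta=1$ with
\begin{equation}\label{part}
|\partial^\alpha\theta|\leq C\epsilon\mu^\alpha\quad(0<|\alpha|\leq4),\qquad\epsilon=\sqrt c+e^{-Y/2}.
\end{equation}

We claim that $\mathcal N(f)\leq C\|e^\Phi p(D)f\|$ when $f$ is supported in one rectangle. There $\Phi=bx_1+e^{x_2}+\text{const}+O(1)$, for a constant $b$ with $\mu_1^2\leq C(1+|b|)$ and $|b|\leq Cc\mu_2^2$. So we may replace $\Phi$ by $bx_1+F$, where $F=e^{x_2}$. For functions $h$ of $x_2$ and any $z\in\CC$, an integration by parts gives
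\[
\|e^F(D_2-z)h\|\geq\|e^F\sqrt{F''}\,h\|.
\]
Take the Fourier transform of $e^{bx_1}f$ in $x_1$, and split $p$ into linear factors in $D_2$. As $p^{(0,k)}$ is a sum of products in which $k$ factors are omitted, we obtain
\begin{equation}\label{normal}
\sum_k\|e^\Phi\mu_2^kp^{(0,k)}(D)f\|\leq C\|e^\Phi p(D)f\|.
\end{equation}
Now take a partition of unity $\sum\vartheta(x_2)=1$ at scale $\mu_2^{-1}$. On $\supp(\vartheta f)$ the weight is affine up to $O(1)$, with gradient $(b,\tau)$ where $\tau\approx\mu_2^2$. For $\im\zeta=(b,\tau)$, each symbol occurring in $\mathcal N$ is bounded by $C\tilde p+C(1+|b|)^{1/2}|\zeta|^3$. By Lemma \ref{lm32} and Plancherel's formula,
\[
\mathcal N(\vartheta f)\leq C\sum_k\|e^\Phi\mu_2^kp^{(0,k)}(D)(\vartheta f)\|.
\]
Summing the squares, and using Leibniz' formula and \eqref{normal}, proves the claim.

The claim, Leibniz' formula and \eqref{part} give
\[
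\mathcal N(u)^2\leq C\sum_\theta\|e^\Phi p(D)(\theta u)\|^2\leq C\|e^\Phi p(D)u\|^2+C\epsilon^2\mathcal N(u)^2.
\]
The last term is absorbed when $\epsilon$ is small.
\end{proof}

\section{Approximate solutions}\label{sec4}

We now assume the hypotheses of Theorem \ref{thm1}, with $(t_0,x_0)=0$. In particular $m\geq2$. Let $N_0$ be given by Lemma \ref{lm23} for $a(0,0,\cdot)$. Fix $T>0$ and a compact neighborhood $U_0\subset U$ of $[-T,T]\times\{0\}$ such that the lemma applies to $a(t,x,\cdot)$ for all $(t,x)\in U_0$.

At the glancing points given by the lemma, $v=\nabla_\xi a(t,x,\zeta)$ is bounded, and $|\im v|$ is bounded below by \eqref{euler}. So there are a constant $M$ and complex symmetric matrices $H$ with
\begin{equation}\label{H}
Hv=-\nabla_xa(t,x,\zeta),\qquad|H|\leq M-1,
\end{equation}
where $|H|$ is the operator norm. Our solution will vanish on the compact convex set $\{\psi\leq0\}$, where
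\begin{equation}\label{psi}
\psi(t,x)=|N_0\cdot x|+M|x|^2+\rho\,(t^2/T^2-1).
\end{equation}
We fix $\rho>0$ so small that this set lies in the interior of $U_0$, and that Lemma \ref{lm23} applies to $q=\pm N_0+2Mx$ near it. We work in $\{0<\psi<\epsilon\}$, and decrease $\epsilon$ finitely many times without comment. Put
\[
\lambda=e^{1/\psi},\qquad E=e^{-\lambda},\qquad Ju=(u,\nabla_xu).
\]
A smooth function $f$ is called \emph{moderate} if $|\partial_{t,x}^\alpha f|\leq C_\alpha\lambda^{C_\alpha}E$ for all $\alpha$. It is called \emph{negligible} if $|\partial_{t,x}^\alpha f|\leq C_{\alpha,k}\lambda^{-k}E$ for all $\alpha$ and $k$. For a family of functions, the constants are required to be uniform.

Consider the maximal closed dyadic cubes $Q\subset\{\psi>0\}$ in $\R^{1+n}$ whose side is at most $\min_Q\lambda^{-3}$. They form a locally finite cover of $\{\psi>0\}$ and have disjoint interiors. We keep those which meet $\{\psi<\epsilon\}$. Let $\lambda_Q$ and $E_Q$ be the values of $\lambda$ and $E$ at the center of $Q$. Since $\psi=1/\log\lambda$ is Lipschitz, $\lambda\approx\lambda_Q$ within distance $O(\lambda_Q^{-2/5})$ of $Q$. Hence $Q$ has side comparable to $\lambda_Q^{-3}$, and $E\approx E_Q$ on the doubled cube $2Q$. Comparing volumes,
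\begin{equation}\label{count}
\#\{Q:\lambda_Q\leq R\}\leq CR^{3n+3}.
\end{equation}

\begin{lemma}\label{lm41}
There are smooth functions $w_{Q,j}$, $0\leq j\leq n$, supported within distance $O(\lambda_Q^{-2/5})$ of $Q$, such that:
\begin{enumerate}
\item the family $w_{Q,j}$ is moderate, and the family $Pw_{Q,j}$ is negligible;
\item at every point of $Q$, the square matrix with columns $Jw_{Q,j}/E_Q$ has an inverse of norm at most $\lambda_Q^C$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $(t_Q,x_Q)$ be the center of $Q$. Put $\tau=\lambda_Q\log^2\lambda_Q$ and $q=\pm N_0+2Mx_Q$, with the sign chosen so that $\pm N_0\cdot x_Q\geq0$. Let $\zeta$ be the glancing point of $a(t_Q,x_Q,\cdot)$ given by Lemma \ref{lm23}, with $\im\zeta=-q$. Let $v,H$ be as in \eqref{H}, and $a_0=a(t_Q,x_Q,\zeta)\in i\R$.

Move the origin to $(t_Q,x_Q)$. Since $v\cdot q=0$, we can rotate the space variables so that $q$ is parallel to $e_n$ and $\im v$ is parallel to $e_1$. Then
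\begin{equation}\label{vn}
v_n=0.
\end{equation}
We introduce the variables
\[
s=\tau^2t,\qquad y'=\tau^{2/5}x',\qquad y_n=\tau^{3/5}x_n,
\]
and work in the box where $s$ and all $y_j$ have modulus less than $\pi$. Put $\varphi(x)=\zeta\cdot x+\frac12Hx\cdot x$.

\emph{Step 1: comparison with $E$.} In the box,
\[
\psi(t,x)-\psi(0,0)\geq q\cdot x+M|x|^2-C\tau^{-2},
\]
and the right hand side is $O(\tau^{-3/5})$. The function $\sigma\mapsto-e^{1/\sigma}$ is increasing. Its derivative at $\psi(0,0)$ is $\tau$, and its second derivative nearby is $O(\tau\log^2\tau)$. Taylor's formula gives $\log(E/E_Q)\geq\tau q\cdot x+M\tau|x|^2-C$. Therefore
\begin{equation}\label{env}
E_Q|e^{i\tau\varphi}|\leq CEe^{-\tau|x|^2}\leq CE\exp(-\tau^{1/5}|y'|^2).
\end{equation}

\emph{Step 2: the conjugated operator.} Let $k\in\CC^n$ satisfy $|k|\leq1$ and $v\cdot k\in i\R$. Set
\[
\Psi_k=\exp\big(i\tau\varphi(x)+ik\cdot y-(\tau^{2m}a_0+\tau^{2m-3/5}v\cdot k)\,t\big).
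\]
The coefficient of $t$ is imaginary, so $|\Psi_k|\approx|e^{i\tau\varphi}|$. We claim that
\begin{equation}\label{conj}
\Psi_k^{-1}P\Psi_k=\tau^{2m-3/5}\big(v\cdot D_y+\tau^{-1/5}R\big),
\end{equation}
where $R$ is a differential operator in $(s,y)$ whose coefficients are bounded in $C^\infty$, uniformly in $Q$ and $k$. Indeed,
\[
e^{-i\tau\varphi}Ae^{i\tau\varphi}=\sum_{|\alpha|\leq2m}\tau^{2m-|\alpha|}\Big(\frac1{\alpha!}\partial_\xi^\alpha a(t,x,\zeta+Hx)+O(\tau^{-1})\Big)D_x^\alpha.
\]
By \eqref{H}, the bracket for $\alpha=0$ is $a_0+O(\tau^{-4/5})$. For $\alpha=e_j$ it is $v_j+O(\tau^{-2/5})$. Each $D_{x_j}$ costs at most $\tau^{3/5}$ in the new variables, and the term containing $v_n$ is absent by \eqref{vn}. So all these errors, and all terms with $|\alpha|\geq2$, have coefficients $O(\tau^{2m-4/5})$. The same is true of $\partial_t=\tau^2\partial_s$, since $m\geq2$. The bounds are preserved by differentiation in $(s,y)$, and \eqref{conj} follows.

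\emph{Step 3: the amplitude.} For $l\in(\mathbb Z+\frac12)^{n-1}$ we have $|v\cdot(l,0)|\geq\frac12|\im v|$. Given $f$, expand $\chi(2|y'|/3)f$ in the orthogonal basis $e^{il\cdot y'}$ of $L^2((-\pi,\pi)^{n-1})$, and divide the coefficients by $v\cdot(l,0)$. Call the result $Gf$. The operators $G$ are uniformly bounded on $C^\infty$, they do not enlarge supports in $(s,y_n)$, and $v\cdot D_yGf=f$ for $|y'|\leq1$. Define
\[
b_k=\chi(|y'|)\sum_{r=0}^K(-\tau^{-1/5}GR)^r\big[\chi(s)\chi(y_n)\big].
\]
We let $K=K(\tau)$ tend to infinity so slowly that, for $1\leq r\leq K$, the $r$-th term of the sum has $C^{K+2m}$ norm at most $\tau^{-r/6}$. Then $b_k$ is supported in the box and is bounded in $C^\infty$. Near the origin, $b_k=1+o(1)$ in $C^1$.

For $|y'|\leq1$ the sum telescopes, and $(v\cdot D_y+\tau^{-1/5}R)b_k$ is $O(\tau^{-\infty})$ in $C^\infty$. For $|y'|\geq1$ the last factor in \eqref{env} is $O(\tau^{-\infty})$. So the functions $E_Q\Psi_kb_k$ satisfy (1).

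Finally, take $k^0=0$ and $k^j=\sigma_je_j$, where $|\sigma_j|=1$ and $\sigma_jv_j\in i\R$. Put $w_{Q,j}=E_Q\Psi_{k^j}b_{k^j}$. On $Q$ we have $(s,y)=o(1)$. There the value and the $y$-gradient of $e^{ik^j\cdot y}b_{k^j}$ form the vector $(1,ik^j)+o(1)$, and these $n+1$ vectors form a matrix with bounded inverse. As $|\Psi_0|\approx1$ on $Q$, the triangular map $(f,\nabla_yf)\mapsto J(\Psi_0f)$ has an inverse of norm at most $\tau^C$. This proves (2).
\end{proof}

\section{Proofs of Theorem \ref{thm1} and Theorem \ref{thm2}}\label{sec5}

We use two ways of correcting an approximate solution. The first is local solvability. If a real function $f\in C^\infty$ is supported in a fixed compact subset of $X$, there is a real $w\in C^\infty$ such that, near this compact set,
\begin{equation}\label{solve}
Pw=f,\qquad\|w\|_{C^k}\leq C_k\|f\|_{C^{k'}}\quad\text{for all }k,
\end{equation}
where $k'$ depends only on $k$, $m$ and $n$. To see this, extend $P$ to a uniformly parabolic operator with constant coefficients outside a compact set, and solve the forward Cauchy problem with zero data (see \cite[Chapters 9 and 10]{F}).

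The second works along the nodal set. Let $u,f$ be real and smooth, with $Ju\neq0$ on $\supp f$. Define the smooth function
\begin{equation}\label{h}
h=\frac{(-1)^mf}{(2m)!\,\big(a(t,x,\nabla_xu)+u^{2m}\big)},
\end{equation}
with $h=0$ off $\supp f$. In the expansion of $P(u^{2m}h)$, the terms with no undifferentiated factor $u$ add up to $(-1)^m(2m)!\,a(t,x,\nabla_xu)h$. Hence
\begin{equation}\label{nodal}
P(u^{2m}h)=f+Wu.
\end{equation}
Here $W$ is a finite sum of products, each made of a fixed smooth coefficient, $2m-1$ factors of the form $\partial^\alpha u$, and one factor $\partial^\alpha h$.

\begin{proof}[Proof of Theorem \ref{thm1}]
We keep the notation of Section \ref{sec4}.

\emph{Step 1: a random sum.} Let $c_{Q,j}$ be independent random variables, uniformly distributed in the unit disc of $\CC$, and put
\[
u_0=\re\sum_{Q,j}c_{Q,j}w_{Q,j}.
\]
By \eqref{count}, only $O(\lambda^{3n+3})$ terms are nonzero near any point. So $u_0$ is moderate and $Pu_0$ is negligible, with constants independent of the $c_{Q,j}$.

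Fix a point of $Q$. By Lemma \ref{lm41}, the random vector $\sum_jc_{Q,j}Jw_{Q,j}/E_Q\in\CC^{n+1}$ has modulus and density at most $\lambda_Q^C$. So its real part also has a density bounded by a power of $\lambda_Q$. Conditioning on the coefficients of the other cubes, we find at this point
\begin{equation}\label{prob}
\mathbb P(|Ju_0|\leq\delta E_Q)\leq\lambda_Q^C\delta^{n+1},\qquad\delta>0.
\end{equation}
For a large integer $\ell$, let $Q^*$ be the set of points of $Q$ within distance $\lambda_Q^{-\ell}$ of $\partial Q$. We want
\begin{equation}\label{collar}
|Ju_0|\geq\lambda_Q^{-\ell}E_Q\quad\text{on }Q^*.
\end{equation}
The $n$ dimensional set $\partial Q$ has a $\lambda_Q^{-\ell}$-net with $O(\lambda_Q^{n\ell})$ points. If \eqref{collar} fails, then $|Ju_0|\leq\lambda_Q^{C-\ell}E_Q$ at one of them, because $u_0$ is moderate. By \eqref{prob}, this has probability at most $\lambda_Q^{C'-\ell}$, with $C'$ independent of $\ell$. By \eqref{count}, we can fix $\ell$ so that these probabilities are summable. By the Borel--Cantelli lemma, we can fix the coefficients so that \eqref{collar} holds for all but finitely many cubes. After decreasing $\epsilon$, it holds for all the cubes under consideration.

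\emph{Step 2: correction inside the cubes.} Cut off $Pu_0$ to $2Q$, by a function equal to $1$ on $Q$, and apply \eqref{solve}. We get $w_Q$ with $Pw_Q=Pu_0$ on $Q$, all of whose derivatives are $O(\lambda_Q^{-\infty}E_Q)$. Let $\theta_Q$ be a real cutoff function supported in the interior of $Q$, equal to $1$ on $Q\setminus Q^*$, with $\partial^\alpha\theta_Q=O(\lambda_Q^{\ell|\alpha|})$. Put
\[
u_1=u_0-\sum_Q\theta_Qw_Q.
\]
Then $u_1-u_0$ and $f=Pu_1$ are negligible, and $f$ is supported in $\bigcup Q^*$. On each $Q^*$ we have $|Ju_1|\geq\frac12\lambda_Q^{-\ell}E_Q$.

\emph{Step 3: correction along the nodal set.} Define $h$ and $W$ by \eqref{h} and \eqref{nodal} with $u=u_1$. On $\supp f$ the denominator of $h$ is at least $C^{-1}(\lambda^{-\ell}E)^{2m}$. So all derivatives of $h$ are $O(\lambda^{-\infty}E^{1-2m})$, and all derivatives of $W$ and of $u_1^{2m-1}h$ are $O(\lambda^{-\infty})$. Thus
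\[
u_2=(1-u_1^{2m-1}h)u_1\quad\text{satisfies}\quad Pu_2=V_2u_2,\qquad V_2=-\frac W{1-u_1^{2m-1}h}.
\]
Since $\lambda^{-1}=e^{-1/\psi}$, the functions $u_2$ and $V_2$ extend smoothly by zero to $\{\psi\leq0\}$. Moreover $Ju_2\neq0$ on each $\partial Q$. This is already a local counterexample.

\emph{Step 4: extension to $X$.} Let $F$ be the union of $\{\psi\leq0\}$ and the cubes which meet $\{\psi\leq\epsilon'\}$, for a small $\epsilon'>0$. Then $F\subset U$ is compact, $Pu_2=V_2u_2$ near $F$, and $Ju_2\neq0$ on $\partial F$. Choose a real $u_3\in C^\infty(X)$ equal to $u_2$ near $F$ and to $1$ outside a compact subset of $U$. All further changes will have compact support in $U\setminus F$.

The zeros of $Ju_3$ outside $F$ form a compact subset of $U\setminus F$. Add to $u_3$ a small affine function of $x$, multiplied by a cutoff function equal to $1$ near this set. By Sard's theorem, we can do this so that all zeros of the map $Ju_3:X\setminus F\to\R^{1+n}$ are nondegenerate. They are then finite in number.

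Let $z=(t,x)$ be coordinates centered at one of these zeros, so that $|Ju_3|\geq|z|/C$ nearby. Given $k$, there is a real polynomial $\pi_k$ with
\[
\pi_k-u_3=O(|z|^3),\qquad P\pi_k=O(|z|^k).
\]
Indeed, the coefficient of $\partial_1^{2m}$ in $P$ is nonzero. So the Cauchy--Kovalevskaya recursion turns the Taylor series of $u_3$ into a formal solution by changing only terms divisible by $x_1^{2m}$, and $2m\geq4$. If $k$ is large, \eqref{solve} gives $w_r$ with $Pw_r=\chi(|z|/r)P\pi_k$ and $\|w_r\|_{C^1}=O(r^3)$ as $r\to0$. Replace $u_3$ by
\[
u_3+\chi(|z|/r)(\pi_k-w_r-u_3).
\]
This function is annihilated by $P$ for $|z|<r$. The change in $Ju_3$ is $O(r^2)$, so for small $r$ no zero appears in $r/2\leq|z|\leq2r$.

Doing this at each zero, we obtain $u_4$. Now $Pu_4$ is a smooth multiple of $u_4$ near $F$, near the zeros of $Ju_4$, and outside a compact subset of $U$. So there is a real $\theta\in C_c^\infty(U\setminus F)$ such that $Ju_4\neq0$ on $\supp\theta$, and $(1-\theta)Pu_4$ is a smooth multiple of $u_4$ in $X$. Define $h$ and $W$ by \eqref{h} and \eqref{nodal} with $u=u_4$ and $f=\theta Pu_4$. Put
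\[
u=u_4-\chi(u_4/\delta)u_4^{2m}h.
\]
Then
\[
Pu=(1-\theta)Pu_4-Wu_4+P\big((1-\chi(u_4/\delta))u_4^{2m}h\big).
\]
The last term vanishes near $\{u_4=0\}$, so $Pu$ is a smooth real multiple of $u_4$. For small $\delta$, the function $u$ equals $u_4$ times a smooth positive factor $1+O(\delta^{2m-1})$. Hence $Pu=Vu$ with a smooth real $V$. Finally, $u=0$ on the neighborhood $\{\psi<0\}$ of the origin, and $u=1$ outside $U$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
The set $Z=\{x\in\Omega:(t_0,x)\notin\supp u\}$ is open and nonempty. Suppose that $Z\neq\Omega$. Since $\Omega$ is connected, there is an open ball contained in $Z$ with a boundary point $x_*\in\Omega\setminus Z$. By an affine change of variables we may assume that $(t_0,x_*)=0$, that the principal symbol of $L$ there is $|\xi|^2$, and that $Z$ contains a ball with inner normal $e_n$ at $0$.

Replace $u$ by $u(\epsilon^{2m}t,\epsilon x)$. For small $\epsilon$, the rescaled operator satisfies the assumption of Lemma \ref{lm31}, and the constant in \eqref{ineq} is $O(\epsilon^{m/2})$. Also $x_n\leq C\epsilon|x|^2$ on $\supp u\cap X_0\cap\{t=0\}$, which implies $\phi\leq-\gamma|x|^2/2$ there.

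Take $\theta\in C_c^\infty(X_0)$ equal to $1$ near $0$. On the compact set $\supp u\cap\supp d\theta$ we have $\phi<0$ where $t=0$. So for a large $\beta$ we have $\phi\leq-c<0$ on all of this set. By regularization, \eqref{carl} applies to $\theta u$. Its constant does not depend on $\beta$ or $\epsilon$, so the terms coming from \eqref{ineq} are absorbed if $\epsilon$ was chosen small. We obtain $\|e^{\tau\phi}\theta u\|\leq Ce^{-c\tau}$. Letting $\tau\to\infty$ shows that $u=0$ near the origin. This contradicts $x_*\notin Z$.
\end{proof}

\section{The planar case and controllability}\label{sec6}

We first show that Corollary \ref{cor} is false in two space dimensions.

\begin{proposition}\label{plane}
Let $n=2$, and let $a$ be any positive form of degree four. Suppose that $\partial_tu,\partial_x^\alpha u\in L^2_{\rm loc}(X)$ for $|\alpha|\leq4$, and that locally in $X$
\[
|\partial_tu+a(D_x)u|\leq C\sum_{|\alpha|\leq3}|\partial_x^\alpha u|.
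\]
If $u$ vanishes near $(t_0,x_0)$, then it vanishes near $\{t_0\}\times\Omega$.
\end{proposition}

\begin{proof}
By Theorem \ref{thm2} we may assume that $a$ is not a square. Suppose that the conclusion fails, and take $Z$, the ball and $x_*$ as in the proof of that theorem. Rotate so that the inner normal at $x_*$ is $e_2$, and let $c,Y,\Phi$ be given by Lemma \ref{lm33}. Translate so that $t_0=0$ and $x_*=(0,d/2)$. If $d>0$ is small, the segment $\{x_2=d,\ c|x_1|\leq d\}$ lies in the ball. So for a large $\beta$ the pyramid
\[
\{\nu\leq x_2\leq d\},\qquad\nu=\max(c|x_1|,\beta|t|),
\]
lies in $X$, and $u$ vanishes near its face $x_2=d$. We restrict $u$ to a small neighborhood of the pyramid and extend it by zero for $x_2>d$.

For large $K$, take a cutoff function $\theta_K$ with $\partial^\alpha\theta_K=O(K^{|\alpha|})$ such that
\[
\theta_K=1\ \text{ if }Kx_2\geq\max(Y+1,K\nu-1),\qquad\theta_K=0\ \text{ if }Kx_2\leq\max(Y,K\nu-2).
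\]
Put $\Phi_K=\Phi(Kx)-\cosh(K\beta t)$ and $f=\theta_Ku$. We rescale Lemma \ref{lm33}, use Plancherel's formula in $t$, and apply the result to $e^{-\cosh(K\beta t)}f$. Since $|\partial_t\Phi_K|\leq CKe^{Kx_2}$ on $\supp f$, this gives
\[
\sum_{|\alpha|\leq3}K^{4-|\alpha|}\|e^{\Phi_K+(3-|\alpha|)Kx_2}D_x^\alpha f\|\leq C\|e^{\Phi_K}(\partial_t+a(D_x))f\|+CK\|e^{\Phi_K+Kx_2}f\|.
\]
As $x_2>0$ on $\supp f$, the last term and the terms coming from the differential inequality are absorbed for large $K$. On $\supp d\theta_K$ we have $Kx_2\leq Y+1$ or $K\nu\geq Kx_2+1$, and in both cases $\Phi_K\leq e^{Y+1}$. Therefore $\|e^{\Phi_K}f\|\leq CK^4$. On a fixed neighborhood of $(0,x_*)$, however, $f=u$ and $\Phi_K\geq e^{Kd/4}$ for large $K$. So $u$ vanishes there, which contradicts $x_*\notin Z$.
\end{proof}

We end with a consequence for control theory, which should be compared with the positive results in \cite{EMZ,GK}.

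\begin{corollary}
Let $A$ be as in \eqref{P}, with coefficients independent of time, on the torus $\mathbb T^n$ with $n\geq3$. Suppose that $a(x_0,\cdot)$ is not a power of a quadratic form. Then for every $T_0>0$ there are a ball $\omega$ centered at $x_0$ and a smooth real potential $V(t,x)$ such that
\[
\partial_ty+Ay=Vy+1_\omega f
\]
is neither approximately controllable nor null controllable in $L^2(\mathbb T^n)$ in time $T_0$.
\end{corollary}

\begin{proof}
Apply the proof of Theorem \ref{thm1} to $\partial_t+A^*$, where $A^*$ is the formal adjoint, with $U$ the product of $\R$ and a small ball around $x_0$. Since $a$ is independent of $t$, the number $T$ in \eqref{psi} is arbitrary, and we take $T>T_0$. The resulting solution $u$ vanishes on $[0,T_0]\times\omega$ for some ball $\omega$, and extends by $1$ to the torus.

The function $w(t)=u(T_0-t)$ solves $-\partial_tw+A^*w=Vw$ with a smooth real $V$. Hence $\int y(t)w(t)\,dx$ is constant on $[0,T_0]$, whatever the control $f$ is. Neither $w(0)$ nor $w(T_0)$ is zero. So the initial state $w(0)$ cannot be driven to zero, and the states reachable from zero are not dense.
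\end{proof}

\end{document}
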